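# Functorial transfer between relative trace formulas in arbitrary rank: the deep regular spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be an affine homogeneous spherical variety for a split $p$-adic group, with connected generic Borel stabilizers, and let $G^*$ be the split group with the same dual group. Sakellaridis proposed to compare the relative trace formula of $X\times X/G$ with the Kuznetsov formula of $G^*$ by a transfer operator, and constructed this operator in rank one.

We establish the local comparison in every rank, on a part of the spectrum of Plancherel density one. On that part we decompose $L^2(X)$ into irreducibles indexed by characters of the maximal tori of $G^*$. We prove that the relative characters descend to $X\times X/\!/G$, and we construct the operator that pulls them back to Bessel distributions. The identities are exact, hold in every residual characteristic, and use no classification. The main step is to quantize Knop's invariant collective motion.

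## 1. Introduction

### 1.1. Relative functoriality

Sakellaridis and Venkatesh [SV] conjecture that the Plancherel formula of a spherical $G$-variety $X$ is an integral over the tempered parameters of its dual group $\check G_X$. Let $G^*$ be the split group dual to $\check G_X$. The proposal of [S1, S3] refines this conjecture in two ways.

- **Stability.** The Plancherel densities of $X$ depend only on the pushforward of a test measure to $\mathfrak C_X=X\times X/\!/G$.
- **Transfer.** An operator of geometric nature, from Kloosterman integrals for $G^*$ to measures on $\mathfrak C_X$, pulls these densities back to Bessel distributions.

In [S1] the operator is constructed when $\check G_X$ is $\mathrm{SL}_2$ or $\mathrm{PGL}_2$, and the extension to higher rank is left as a problem. There $\mathfrak C_X$ need no longer be a Chevalley quotient, and most varieties are not symmetric. We prove both assertions for arbitrary rank, for parameters that are regular and sufficiently ramified.

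### 1.2. Notation and the main results

Let $F$ be a finite extension of $\mathbb Q_p$, and $\psi$ a nontrivial additive character. We write $X$ for $X(F)$ when no confusion arises, and $\mathcal F(X)$ for its Schwartz functions. Groups act on the left.

Following [S2], a spherical variety is *excellent* if it is affine and homogeneous, and the map $A\to A_X$ of universal Cartans has connected kernel. Throughout, **$(G,X)$ is a pure inner form of an excellent variety for a split group, and $X(F)\neq\emptyset$.** Examples are the varieties of [S1], all split reductive groups, $\mathrm{GL}_{2n}/\mathrm{Sp}_{2n}$, $\mathrm{SO}_{2n+1}/\mathrm{GL}_n$, and $(\mathrm{SO}_n\times \mathrm{SO}_{n+1})/\mathrm{SO}_n$. The group $G^*$ has Cartan $A_X$ and Weyl group $W_X$ [SV, KS].

Put $r=\dim A_X$, $\mathfrak c=\mathfrak a_X^*/\!/W_X$ and $M=T^*X$. Let $\mu:M\to\mathfrak g^*$ be the moment map, and $\mu_{\rm inv}:M\to\mathfrak c$ the invariant moment map. Subscripts, as in $M_a$, denote preimages under $\mu_{\rm inv}$.

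In §2 we specify a dense open subset $\mathfrak c^\circ\subset\mathfrak c$. Over it, Knop's group scheme $J=(A_X\times\mathfrak a_X^*)/W_X$ is a family of tori acting on $M$. It is also the family of regular centralizers of $G^*$.

Fix a point of $\mathfrak c^\circ$ in the image of $M(F)$, and let $T$ be the fiber of $J$ over it. A sufficiently small compact open neighborhood $\Omega$ of this point will be called a *cell*. We identify it with an open subset of $\mathfrak t^*$. For $\varepsilon\in F^\times$, let $\Theta(\Omega)$ be the set of unitary characters $\theta$ of $T$ such that
$$\theta(\exp s)=\psi(-\langle a,s\rangle/\varepsilon^2)$$
on a fixed small lattice of $\mathfrak t$, for some $a=a(\theta)\in\Omega$.

**Theorem 1.2.1.** *For every cell $\Omega$ and all sufficiently small $\varepsilon$, there are a $G$-stable subspace $\mathcal H^0(\Omega)\subset\mathcal F(X)$, with closure $\mathcal H(\Omega)\subset L^2(X)$, and a unitary action $U$ of $T$ on it, commuting with $G$, with the following properties.*

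1. *For $\Phi,\Phi'\in\mathcal H^0(\Omega)$, the integrand of*
$$\mathcal J_\theta(\Phi\otimes\overline{\Phi'})=\int_T\langle U_t\Phi,\Phi'\rangle\,\theta(t)^{-1}dt$$
*is compactly supported, and*
$$\langle\Phi,\Phi'\rangle=\int_{\Theta(\Omega)}\mathcal J_\theta(\Phi\otimes\overline{\Phi'})\,d\theta .$$

2. *For $\theta\in\Theta(\Omega)$, the completion of $\mathcal H^0(\Omega)$ under $\mathcal J_\theta$ is a direct sum of irreducible representations $\Pi_{\theta,O}$, one for each $G(F)$-orbit $O$ in $\mu(M_{a(\theta)}(F))$.*

3. *Disjoint cells give orthogonal subspaces. For a finite disjoint union $\Omega$ of cells, write $\mathcal H(\Omega)$ for the sum. Suppose that $M_\Omega(F)$ is the full preimage in $M(F)$ of a subset of $\mathfrak g^*/\!/G$. Let $\mathcal Z\subset\mu(M_\Omega(F))$ be compact and open, meeting every orbit, and let $\mathfrak k\subset\mathfrak g$ be a sufficiently small lattice. For small $\varepsilon$, the space $\mathcal H(\Omega)$ is the closed $G$-span of all vectors in $L^2(X)$ on which $\exp(\varepsilon\mathfrak k)$ acts by one of the characters*
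$$\chi_Z(\exp\varepsilon Y)=\psi(-\langle Z,Y\rangle/\varepsilon),\qquad Z\in\mathcal Z .$$

4. *Let $\Lambda\subset T_x^*X$ be a lattice with dual lattice $\Lambda^\perp$. Let $\delta_\varepsilon$ be the $L^2$-normalized characteristic function of $\varepsilon^2\Lambda^\perp$ in a chart at $x$. For a finite union $\Omega$ of cells and small $\varepsilon$, the projection of $\delta_\varepsilon$ to $\mathcal H(\Omega)$ has squared norm at least $\operatorname{vol}(\Lambda\cap M_\Omega)/\operatorname{vol}(\Lambda)$.*

The last ratio tends to $1$ as $\Omega$ grows. This is the meaning of "density one".

Let $N\subset G^*$ be maximal unipotent and $\nu:N\to\mathbb G_a$ nondegenerate. Parts (1)–(3) also hold for the Whittaker model with character $\psi(\nu/\varepsilon^2)$, which is $G^*(F)$-conjugate to $\psi\circ\nu$. There is then a single orbit $O$, and the resulting $\mathcal J_\theta^K$ is a Bessel distribution. Kloosterman integrals are measures on the torus $A_X\subset G^*$, which parametrizes the open Bruhat cell.

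To state the transfer we use *wave packets*. For a covector $\eta=(q,p)$ on an $n$-dimensional manifold, and a Schwartz function $\varphi$ called the *profile*, put
$$W_\eta\varphi(y)=|\varepsilon|^{-n/2}\,\psi\Big(\frac{p\cdot(y-q)}{\varepsilon^2}\Big)\,\varphi\Big(\frac{y-q}{\varepsilon}\Big).$$
For a compact open set $\mathcal K$ of covectors, let $\mathcal W(\mathcal K)$ be the span of the $W_\eta\varphi_0$ with $\eta\in\mathcal K$, where $\varphi_0$ is the characteristic function of the standard lattice. On $X\times X$ we use the packets $W_\xi\varphi\otimes\overline{W_{\xi'}\varphi'}$. Volume forms identify functions with measures.

In §2.3 we define open embeddings
$$T^*A_X\xleftarrow{\ \beta^K\ }J^\circ\xrightarrow{\ \beta\ }T^*\mathfrak C_X$$
of a dense open subset $J^\circ\subset J$. View $j\in J^\circ$ as an element of $G^*$ centralizing a point of the Kostant section. Write its Bruhat decomposition as $j=n_1\dot w_0dn_2$, and put $S(j)=\nu(n_1)+\nu(n_2)$. Finally, let $\Gamma\subset M\times M$ be the set of pairs $(\xi,j\xi)$, with its map to $J$.

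**Theorem 1.2.2.** *Let $\mathcal C\subset J^\circ(F)$ be compact and open, lying over a cell $\Omega$. Let $\mathcal N\subset M_\Omega\times M_\Omega$ be a compact open set such that $\mathcal N\cap\Gamma$ has image $\mathcal C$. The following hold for all sufficiently small $\varepsilon$.*

1. *Pushforward to $\mathfrak C_X$ maps $\mathcal W(\mathcal N)$ onto $\mathcal W(\beta\mathcal C)$, and every $\mathcal J_\theta$ factors through it. Likewise, every $\mathcal J^K_\theta$ descends to the space $\mathcal W(\beta^K\mathcal C)$ of Kloosterman integrals.*

2. *There is a unique linear isomorphism $\mathcal T:\mathcal W(\beta^K\mathcal C)\to\mathcal W(\beta\mathcal C)$ such that*
$$\mathcal J_\theta(\mathcal Tf)=\mathcal J_\theta^K(f)\qquad\text{for all }\theta .$$
*It is given by*
$$\mathcal T\,W_{\beta^K(j)}\varphi=|\varepsilon|^{\dim X-\dim G^*/N}\;\psi(-S(j)/\varepsilon^2)\;W_{\beta(j)}B_j\varphi ,$$
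*for $\varphi$ in any fixed finite set. Here $B_j$ is independent of $\varepsilon$, and is a nonzero multiple of the Weil operator attached to the differential of $\beta\circ(\beta^K)^{-1}$.*

For example, let $X=\mathrm{SL}_2$. Then $\beta(j)$ lies over the trace $c$ of $j$, $\beta^K(j)$ lies over its lower left entry $\zeta$, and $S=c/\zeta$. This is the phase of the Fourier convolution in [S1].

These theorems fall short of the full conjecture. They do not reach bounded depth or singular parameters, so they say nothing about the $L$-value of $X$ or the fundamental lemma. They use $G^*$ only through $(A_X,W_X)$ and its Whittaker model. The action $U$ is canonical up to a character of $T$, chosen independently of $\varepsilon$. The representations $\Pi_{\theta,O}$ come from characters of twisted Levi subgroups (Remark 6.1.1), as [SV] leads one to expect, but we do not compare them with any construction of Arthur packets.

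### 1.3. Earlier work and outline of the proof

The idea that transfer operators quantize Knop's group scheme is due to Sakellaridis, who verified it in rank one [S2]. Relative character identities in rank one appear in [S3, GW], and [MW] proves fundamental lemmas for a particular comparison in higher rank. For real groups, Harris and Oshima [HO] relate the asymptotic support of the Plancherel measure to the image of the moment map.

Microlocal methods for relative characters were developed by Nelson and Venkatesh [NV]; see [Ha] for a $p$-adic case. The use of Heisenberg and Weil representations, and the intertwining argument that begins the proof of Proposition 5.1.1(2), go back to Howe [Ho]; see also [AR].

Section 2 recalls Knop's torus action and constructs $\beta$. Section 3 sets up an exact calculus of wave packets. To move packets along the torus action, we must lift that action to profiles. The obstruction is a Maslov index, and Section 4 shows that it is symmetric and independent of the rational orbit. This is the source of stability.

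Section 5 shows that the resulting operators commute with all of $G$, although the calculus controls only bounded elements. The reason is that the relevant unbounded elements lie in a stabilizer, which acts linearly in a Luna chart. In Section 6, both spaces of test measures are identified with the same space of functions on $T$.

## 2. The moment map and the double quotient

### 2.1. Regular semisimple vectors

We treat two cases together.

- **(A)** The pair $(G,X)$ is as above, and $\tilde X=X\times\mathbb G_a$.
- **(W)** We have $G=G^*$ and $X=G^*/N$, with the $\mathbb G_a$-torsor $\tilde X=G^*/\ker\nu$.

Elements of $\mathcal F(X)$ are regarded as functions on $\tilde X$ with $\Phi(\tilde x+s)=\psi(s/\varepsilon^2)\Phi(\tilde x)$. Let $\tilde M$ consist of the covectors on $\tilde X$ with value $1$ on the generator of $\mathbb G_a$, and let $\lambda$ be its Liouville form. Then
$$M=\tilde M/\mathbb G_a=\{(x,Z)\in X\times\mathfrak g^*:\ Z|_{\mathfrak g_x}=\nu_x\},\qquad\mu(x,Z)=Z.$$
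Here $\nu_x=0$ in case (A), and $\nu_x$ is the conjugate of $d\nu$ in case (W).

Identify $\mathfrak g$ with $\mathfrak g^*$ by the trace form of a faithful representation. Fix an equivariant embedding of $X$ in a $G$-module $V$. In case (A) take it closed. In case (W) use highest weight vectors for a set of generators of the dominant weights.

**Proposition 2.1.1.** *There is a dense open $\mathfrak c^\circ\subset\mathfrak c$, which is the preimage of a subvariety of $\mathfrak g^*/\!/G$ and is finite étale over it, such that the following hold for $\xi=(x,Z)\in M_a$, $a\in\mathfrak c^\circ$.*

1. *The map $\mu_{\rm inv}$ is smooth at $\xi$, and $M_a$ is one geometric $G$-orbit.*
2. *The element $Z$ is semisimple. Put $L=G_Z$ and $L_1=G_\xi$. Then $L_1$ is connected, and is the kernel of a canonical surjection $p:L\to J_a$. The element $Z$ belongs to $\operatorname{Lie}(J_a)^*$ and has image $a$. The group $L_1$ depends only on $Z$, and is locally constant when $Z$ varies with $L$ fixed.*
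3. *The set of weights of $J_a$ occurring in the vector $x\in V^{L_1}$ is locally constant, and its convex hull contains $0$ in its interior.*

*Proof.* In case (W), statements (1) and (2) are Kostant's description of his section [Ko], and $L_1=1$. Every Borel subalgebra containing $Z$ is opposite to that of $x$, because $\nu_x$ is nondegenerate. So all extreme weights occur in $x$, which gives (3).

In case (A), Knop [K1, K2] proves that (1) holds generically. He also shows that $(Z,L,L_1)$ is conjugate to a triple formed by an element of $\mathfrak a_X^*$, the Levi subgroup $L(X)$, and the kernel of $L(X)\to A_X$. This kernel is connected because $X$ is excellent.

Remove from $\mathfrak a_X^*$ its intersections with its other Weyl conjugates. Then $\operatorname{Lie}(J_a)^*$ is the only conjugate of $\mathfrak a_X^*$ in the center of $\mathfrak l$ that contains $Z$. This proves (2).

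For (3) we may work over $\mathbb C$. Give $V$ a norm invariant under a compact form $G_c$, and let $x\in X$ have minimal norm. By [KN], $G_x$ is the complexification of $G_x\cap G_c$, so $\mathfrak g_x^\perp\cap\mathfrak g_c$ is Zariski dense in $\mathfrak g_x^\perp$. For $Z$ in this real subspace, $L$ is the complexification of $L\cap G_c$, so $Lx$ is closed, again by [KN].

Since $L\cap G_x=L_1$, the torus $J_a$ acts freely on this closed orbit. Hence $0$ is interior to the weight polytope. The set of weights is generically constant, so (3) follows.

Throughout, we remove closed subsets stable under the normalizer of $\mathfrak a_X^*$ in the Weyl group. This gives the first assertion. ∎

**Lemma 2.1.2.** *The set $X(F)$ is a single $G(F)$-orbit.*

*Proof.* This is clear in case (W). In case (A), suppose first that $G$ is split, and write $X=G/H$. Stabilizers on the open Borel orbit are connected, split and solvable, so its $F$-points form one orbit. Every $G(F)$-orbit is open, and so meets the open Borel orbit. Thus $H^1(F,H)\to H^1(F,G)$ has trivial kernel.

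The generic Borel stabilizer meets every component of $H$, so $H$ is connected. The map on $H^1$ is therefore a homomorphism of abelian groups [Kt, Bo], and it is injective. Its fibers parametrize the orbits on the pure inner forms. ∎

### 2.2. The invariant collective motion

Fix $\xi_0\in M(F)$ over $a_0\in\mathfrak c^\circ$, with groups $L$, $L_1$ and $T=L/L_1$. Near $\mu(\xi_0)$, the image of $\mu$ is $G/L\times\mathfrak t^*$. Hence, over a small neighborhood $\Omega$ of $a_0$, the map $\mu_{\rm inv}$ has an analytic section with moments in $\mathfrak t^*$. This identifies $\Omega$ with an open subset of $\mathfrak t^*$, and gives
$$M_\Omega(F)=(G/L_1)(F)\times\Omega,\qquad \lambda=\langle a,g^{-1}dg\rangle+\alpha+ds, \tag{2.1}$$
where $\alpha$ is a one-form on $\Omega$. We take $\Omega$ small enough to embed in $\mathfrak g^*/\!/G$.

The same construction over a finite extension shows that the $G$-variety $M_a$ is locally constant on $\mathfrak c^\circ(F)$, since nearby Galois cocycles are cohomologous. In particular, the condition $M_a(F)\neq\emptyset$ is open and closed.

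The torus $T$ acts on $\tilde M_\Omega$ by right translation on $G/L_1$. This is Knop's action [K3]. It commutes with $G$ and preserves $\mu$. By (2.1),
$$\text{the pullback of }\lambda\text{ under }(t,\xi)\mapsto t\xi\text{ is }\lambda+\langle a,t^{-1}dt\rangle. \tag{2.2}$$

Let $E_\xi$ be the tangent space of $M$ at $\xi$, and $\ell=\ell_\xi$ its vertical Lagrangian. Put $\ell_t=(dt)^{-1}\ell_{t\xi}\subset E_\xi$. The formula $\sigma(l)=(d\,p(l))^{-1}\circ dl$ defines a symplectic representation of $G_{\mu(\xi)}$ on $E_\xi$, and
$$\ell_{p(l)}=\sigma(l)\,\ell. \tag{2.3}$$

### 2.3. The cotangent bundle of the quotient

In case (A), generic $G$-orbits on $X\times X$ are closed [L1]. So the quotient map $\pi$ is smooth over a dense open $\mathfrak C^\circ\subset\mathfrak C_X$, with each fiber a single orbit.

In case (W), the same holds for the open Bruhat cell, with $\mathfrak C^\circ=A_X$. We trivialize the induced $\mathbb G_a$-torsor by $d\mapsto(1,\dot w_0d)$, so that $\pi_*$ is the Kloosterman integral.

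**Proposition 2.3.1.** *There are a dense open $J^\circ\subset J$ and an open embedding $\beta:J^\circ\to T^*\mathfrak C^\circ$ such that, for $j=(a,t)\in J^\circ$ and $\xi\in M_a$, the covector $(\xi,-t\xi)$ is the pullback of $\beta(j)$. On $J^\circ$, the space $\ell\cap\ell_t$ has constant dimension, and $G_\xi$ acts trivially on it.*

*Proof.* Over $\mathfrak C^\circ$, the variety $M\times_{\mathfrak g^*}M$ is the pullback of $T^*\mathfrak C^\circ$. Its subvariety $\Gamma$ is irreducible, and is open by Proposition 2.1.1.

We check that $\Gamma$ dominates $X\times X$. In case (A), its image contains $(x,\exp(Z)x)$ for all small generic $Z\in\mathfrak g_x^\perp$. In case (W), it is dense in $M\times_{\mathfrak g^*}M$, because the regular centralizer scheme is smooth over $\mathfrak c$.

So $\Gamma$ and $\pi^*T^*\mathfrak C^\circ$ share a dense open subset. Its $G$-orbits are both the fibers over $J$ and the fibers over $T^*\mathfrak C^\circ$. This defines the birational map $\beta$.

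If $w\in\ell\cap\ell_t$, then $(w,dt(w))$ is vertical and tangent to $\Gamma$. It is therefore pulled back from a cotangent space of $\mathfrak C^\circ$, and is fixed by $G_\xi$. Shrinking $J^\circ$ makes the dimension constant. ∎

We use the same $\mathfrak c^\circ$ and $J^\circ$ in both cases, and arrange that $J^\circ$ is dense in every fiber. In case (W) the map $\beta$ is $\beta^K$.

Over $\Omega$, embed $J$ in $T^*T$ by $(a,t)\mapsto(t,-a)$. Using $\xi\in\tilde M$ in the definition of $\beta$ gives a lift $\tilde\beta$ to the $\mathbb G_a$-torsors. By (2.2), **$\tilde\beta$ preserves Liouville forms.** Its $\mathbb G_a$-coordinate is $0$ in case (A) and $-S(j)$ in case (W).

## 3. Wave packets

From now on, identities are asserted for $\varepsilon$ sufficiently small. The threshold and the $O$-constants may depend on a compact set of base points, a compact set of group elements, and a finite set of profiles. Unbounded group elements will be pointed out.

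### 3.1. Profiles

Let $Y$ be an analytic manifold with a volume form and a $\mathbb G_a$-torsor, and define $\tilde M$ and $\lambda$ as above. In coordinates, $\xi=(q,p,s)$ and $\lambda=p\,dq+ds$. Set $W_\xi=\psi(-s/\varepsilon^2)W_{(q,p)}$. We suppress $s$ when scalars do not matter.

Put $\rho(u,v)\varphi(y)=\psi(v\cdot y-u\cdot v/2)\,\varphi(y-u)$. Suppose that the images of $\xi'$ and $\xi$ in $M$ differ by $\varepsilon w$. Direct substitution gives
$$W_{\xi'}=\psi\big(-I(\xi,\xi')/\varepsilon^2\big)\,W_\xi\circ\rho(w),\qquad I(\xi,\xi')=\tfrac12(p+p')\cdot(q'-q)+s'-s. \tag{3.1}$$

Each $W_\xi$ is an isometry, and matrix coefficients of $\rho$ have compact support. So packets at $\xi$ and $\xi'$ are orthogonal unless $\xi'=\xi+O(\varepsilon)$. Every profile is a finite combination of vectors $\rho(w)\varphi_0$, so $\mathcal W(\mathcal K)$ contains $W_\xi\varphi$ for $\xi\in\mathcal K$.

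By Taylor's formula, a change of coordinates alters the profile by a linear substitution and a quadratic phase, both independent of $\varepsilon$. The cubic terms are $O(\varepsilon)$, and $\psi$ is trivial on them. Thus the profiles at $\xi$ form an intrinsic space $\mathcal S_\xi$. It is the Schrödinger model, for the Lagrangian $\ell_\xi$, of the Heisenberg representation of $E_\xi$.

The same computation shows that $G$ acts on the bundle of profiles of $X$, and that for bounded $g$,
$$gW_\xi\varphi=W_{g\xi}\,g_*\varphi. \tag{3.2}$$

By the trapezoid rule, $I(\xi,\xi')$ agrees up to $O(\varepsilon^3)$ with the termwise integral of $\lambda$ along any analytic arc from $\xi$ to $\xi'$ over a parameter interval of size $O(\varepsilon)$. Applying this to a one-parameter subgroup gives, for bounded $Y\in\mathfrak g$,
$$\exp(\varepsilon Y)W_\xi\varphi=\psi(-\langle\mu(\xi),Y\rangle/\varepsilon)\,W_\xi\,\rho(Y_\xi)\varphi. \tag{3.3}$$

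### 3.2. Quantization

An *intertwiner* over a symplectic map $h:E_\xi\to E_{\xi'}$ is a nonzero operator $u$ with $u\rho(w)=\rho(hw)u$. It is unique up to a scalar, and is a multiple of a unitary operator. A family of intertwiners is *smooth* if, in coordinates, $u\varphi$ is locally constant in the parameters for every $\varphi$. Smooth unitary families exist locally, because the Weil representation is smooth.

**Lemma 3.2.1.** *Let $\kappa:\mathcal K\to\mathcal K'$ be an isomorphism of compact open sets of covectors, with a lift to the $\mathbb G_a$-torsors that preserves $\lambda$. Let $u_\xi$ be a smooth family of intertwiners over $d\kappa$. Then*
$$W_\xi\varphi\mapsto W_{\kappa\xi}\,u_\xi\varphi$$
*defines an isomorphism $\mathcal W(\mathcal K)\to\mathcal W(\mathcal K')$. It is isometric if the $u_\xi$ are unitary.*

*Proof.* After partitioning $\mathcal K$ and rescaling, we may assume that the $u_\xi$ are unitary. It suffices to compare inner products of two packets before and after the map.

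Both vanish unless $\xi'=\xi+\varepsilon w$ with $w$ bounded. In that case
$$\kappa\xi'=\kappa\xi+\varepsilon\,d\kappa(w)+O(\varepsilon^2),\qquad I(\kappa\xi,\kappa\xi')=I(\xi,\xi')+O(\varepsilon^3).$$
So they agree, by (3.1) and smoothness. The inverse comes from $\kappa^{-1}$. ∎

### 3.3. Canonical intertwiners and pushforward

We recall the following from [Pe, Ra]. Over each $h:E_\xi\to E_{\xi'}$ there is a unique unitary intertwiner $\mathsf F(h)$ with
$$\langle\mathsf F(h)\varphi,\varphi'\rangle=\int_{E_\xi/(\ell_\xi\cap h^{-1}\ell_{\xi'})}(\rho(w)\varphi)(0)\;\overline{(\rho(hw)\varphi')(0)}\;dw \tag{3.4}$$
for some positive Haar measure. The square of this measure is the absolute value of a tensor built by linear algebra from $h$, the symplectic form $\omega$, and the volume forms.

These operators satisfy $\mathsf F(h)\mathsf F(h')=\gamma(\tau)\,\mathsf F(hh')$. Here $\gamma$ is the suitably normalized Weil index. The quadratic form $\tau$ is Kashiwara's form
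$$\omega(w_1,w_2)+\omega(w_2,w_3)+\omega(w_3,w_1)$$
on the direct sum of the three vertical Lagrangians, pulled back to $E_\xi$.

Finally, let $\pi:Y\to C$ be a submersion of relative dimension $d$, and let $\xi$ be the pullback of a covector $\eta$. In coordinates adapted to $\pi$ one sees that
$$\pi_*W_\xi\varphi=|\varepsilon|^{d/2}\,W_\eta R\varphi, \tag{3.5}$$
where $R$ integrates over the fibers of $d\pi$. Let $\mathfrak i\subset E_\xi$ be the isotropic subspace tangent to the set of all pullbacks of $\eta$. Then $E_\eta=\mathfrak i^\perp/\mathfrak i$, and $R$ identifies $\mathcal S_\eta$ with the $\mathfrak i$-coinvariants of $\mathcal S_\xi$.

## 4. The Maslov cocycle of the torus action

### 4.1. Lifting the action to profiles

**Proposition 4.1.1.** *After shrinking $\Omega$, the action of $T(F)$ on $M_\Omega(F)$ lifts to a smooth action on profiles, by unitary intertwiners $u_\xi(t):\mathcal S_\xi\to\mathcal S_{t\xi}$. The lift commutes with $G(F)$. For $(a,t)\in J^\circ$, the ratio of $u_\xi(t)$ to $\mathsf F(dt)$ is the same for all $\xi\in M_a(F)$.*

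*Proof.* Fix $a$, and call $t$ generic if $(a,t)\in J^\circ$. Write $\mathsf F_\xi(t)$ for $\mathsf F(dt)$ at $\xi$. These operators commute with $G(F)$, since they are canonical. Suppose that $t$, $t'$ and $tt'$ are generic. Then
$$\mathsf F_{t'\xi}(t)\,\mathsf F_\xi(t')=c_\xi(t,t')\,\mathsf F_\xi(tt'),\qquad c_\xi(t,t')=\gamma\big(\tau(\ell,\ell_{t'},\ell_{tt'})\big).$$

Let $L$ and $L_1$ be the groups attached to $\xi$. Choose an elliptic maximal torus $D_1\subset L_1$, and let $D\supset D_1$ be the maximal torus of $L$ containing it. Then $D/D_1=T$.

A quadratic space with an action of $D_1$ is the orthogonal sum of its invariants and of components indexed by the Galois orbits of pairs $\pm\chi$ of nonzero weights. If $-\chi$ is not conjugate to $\chi$, the component is hyperbolic. Otherwise it is the trace of a hermitian form for the quadratic extension $F_\chi/F_{\pm\chi}$ of fields of definition. In a given dimension, its Weil index is then a constant times $\eta_\chi(\det)$, where $\eta_\chi$ is the quadratic character of this extension.

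By Proposition 2.3.1 and (2.3), the three Lagrangians are pairwise transversal on every component of nonzero weight. Each has the same multiplicities $m_\chi$ as $\ell\simeq T_x^*X$.

*Step 1: $c_\xi$ is independent of $\xi\in M_a(F)$.* In case (W) there is only one rational orbit, so consider case (A). The map $H^1(F,D_1)\to H^1(F,L_1)$ is surjective [Kt, Lemma 10.2]. So any other point is $\xi'=(x',Z')=g\xi$, where $g\in G(\bar F)$ has its cocycle in $D_1$.

All data at $\xi'$ are twists of those at $\xi$ by this cocycle. Twisting leaves the invariants unchanged, and multiplies each hermitian form by a scalar $\alpha_\chi\in F_{\pm\chi}^\times$. Hence
$$c_{\xi'}(t,t')/c_\xi(t,t')=\prod_\chi\eta_\chi(\alpha_\chi)^{3m_\chi}.$$
Apply the same reasoning to the trace form $Q_x$ on $T_x^*X=\mathfrak g_x^\perp$. It shows that the right side equals $\gamma(Q_{x'})/\gamma(Q_x)$. This is $1$ by Lemma 2.1.2. We now write $c$ for $c_\xi$.

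It follows that $t\mapsto\mathsf F(tt')\mathsf F(t')^{-1}$, with $t'$ and $tt'$ generic, defines a smooth projective action of $T(F)$ on the profiles over $M_a(F)$, with constant scalar multipliers. Its commutator is a continuous bicharacter $e$, generically equal to $c(t,t')/c(t',t)$.

*Step 2: $e=1$.* On $E_\xi^{D_1}$ the torus $T$ acts through $\sigma$, and by (2.3) the contribution to $c$ is the metaplectic cocycle. Commuting elements of a symplectic group have commuting lifts [MVW, Ch. 2, II.5]. So this contribution is symmetric.

Consider a hermitian component. There $\omega$ is the trace of a skew-hermitian form $(\,,)$ over $F_\chi$. By (2.3) and Hilbert's Theorem 90, there are commuting similitudes $g,g'$ of this form, attached to $t,t'$, such that
$$\ell_t=g\ell,\qquad \ell_{t'}=g'\ell,\qquad\ell_{tt'}=gg'\ell .$$

For three transversal Lagrangians with bases $\mathbf b_i$, the determinant of Kashiwara's hermitian form is a constant times $\det(\mathbf b_1,\mathbf b_2)\det(\mathbf b_2,\mathbf b_3)\det(\mathbf b_3,\mathbf b_1)$, as one sees by taking a Schur complement. For the bases $\mathbf b,g'\mathbf b,gg'\mathbf b$ this product is
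$$\operatorname{sim}(g')^{m_\chi}\,\det(\mathbf b,g'\mathbf b)\,\det(\mathbf b,g\mathbf b)\,\det(gg'\mathbf b,\mathbf b).$$
Only the first factor is not symmetric in $g$ and $g'$.

Thus, generically, $e(t,t')=f(t')/f(t)$ for some function $f$. By continuity, $e(t,t')e(t',t'')e(t'',t)=1$ everywhere. Setting $t''=1$ gives $e=1$.

The resulting central extension of $T(F)$ by the circle is therefore abelian. It splits smoothly over an open subgroup, and the splitting extends because the circle is divisible. Choosing one gives the required action over $a_0$.

*Step 3: extension to $\Omega$.* Use (2.1) to identify the tangent spaces over $a$ and $a_0$. The two symplectic forms differ by a self-adjoint, $G\times T$-equivariant operator close to $1$. Its square root gives an equivariant symplectic isomorphism.

At a representative of each of the finitely many $G(F)$-orbits, lift this isomorphism to profiles, smoothly in $a$ and starting from the identity. The lift commutes with the stabilizer up to a character. For $a$ near $a_0$, this character is trivial on a compact generating set, and so is trivial. We may therefore transport the action from $a_0$ to $a$.

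By smoothness, for $a$ near $a_0$ the transported action agrees projectively with the action of Step 1 on a compact generating set of generic elements. Hence the two agree projectively on all of $T(F)$. ∎

## 5. Quantization of the invariant collective motion

### 5.1. Matrix coefficients of wave packets

The next proposition is uniform in the group element, which may be unbounded.

**Proposition 5.1.1.** *Let $\xi,\xi'$ range over a compact subset of $M_{\mathfrak c^\circ}(F)$. There is a compact set $B\subset G$ such that the following hold for small $\varepsilon$.*

1. *For every $l\in G_\xi$, we have $\langle lW_\xi\varphi,W_\xi\varphi'\rangle=\langle l_*\varphi,\varphi'\rangle$.*
2. *If $g\in G$ and $\langle gW_\xi\varphi,W_{\xi'}\varphi'\rangle\neq0$, then $g=blk$, with $b\in B$, $l\in G_\xi$, $k=1+O(\varepsilon)$ and $b^{-1}\xi'=\xi+O(\varepsilon)$.*

*Proof.* Write $\xi=(x,Z)$ and $\xi'=(x',Z')$, with Levi subgroups $L$ and $L'$.

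(1) In case (W), $G_\xi$ is trivial. In case (A), Luna's slice theorem [L2] gives a $G_x(F)$-equivariant analytic isomorphism between $G_x(F)$-stable neighborhoods of $x\in X$ and $0\in T_xX$. Its Jacobian is invariant, so we may assume that it preserves measures. In this chart $l$ is linear and fixes the covector $\xi$. So $lW_\xi\varphi=W_\xi(\varphi\circ l^{-1})$ exactly, for every $l$.

(2) We first reduce to $L$. By (3.3), for a small lattice $\mathfrak k$ the two packets are eigenfunctions of $\exp(\varepsilon\mathfrak k)$, with characters $\chi_Z$ and $\chi_{Z'}$. The $g$-conjugate of $\chi_Z$ must agree with $\chi_{Z'}$ on the group attached to $\mathfrak k\cap\operatorname{Ad}(g)\mathfrak k$. The dual of an intersection of lattices is the sum of the duals, so
$$\operatorname{Ad}(g)\big(Z+O(\varepsilon)\big)=Z'+O(\varepsilon),$$
with constants independent of $g$.

The map $G\times\mathfrak l\to\mathfrak g$ is a submersion at $(1,Z)$. After multiplying $g$ on both sides by elements $1+O(\varepsilon)$, we may therefore assume that the two error terms lie in $\mathfrak l$ and $\mathfrak l'$. By (3.3), this only changes the profiles within a finite set, up to scalars.

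Now $\mathfrak l$ is the sum of the generalized eigenspaces of $\operatorname{ad}(Z+O(\varepsilon))$ with eigenvalues $O(\varepsilon)$, and the other eigenvalues are bounded below. Hence $\operatorname{Ad}(g)\mathfrak l=\mathfrak l'$. Since $L$ has finite index in its normalizer, $g=bl$ with $b$ bounded and $l\in L$. Projecting to the centers gives
$$\operatorname{Ad}(b^{-1})Z'=Z+O(\varepsilon),\quad\text{in the center of }\mathfrak l. \tag{5.1}$$

We next reduce to $L_1$. The supports of the two functions meet, so $l$ moves some point $x+O(\varepsilon)$ into a fixed compact set. Project $L$-equivariantly from $V$ to $V^{L_1}$. By Proposition 2.1.1(3), $p(l)$ is bounded. After changing $b$, we may assume that $l\in L_1$.

It remains to compare $\xi$ with $\xi''=b^{-1}\xi'=(x'',Z'')$. By (5.1) and Proposition 2.1.1(2), $L_1$ fixes $\xi''$. Every $L_1$-invariant linear form on $V$ takes the same value at $x$ and $x''$, up to $O(\varepsilon)$, because the supports meet. Both points lie in $V^{L_1}$, so $x''=x+O(\varepsilon)$.

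Work in a chart at $x$ in which $L_1$ is linear. Translate by $\varepsilon v$, with $v$ in a small lattice of $(T_xX)^{L_1}$. Both $lW_\xi\varphi$ and the packet at $\xi''$ are eigenfunctions of these translations, and their characters must agree. So the two covectors agree on $(T_xX)^{L_1}$ up to $O(\varepsilon)$. Both are $L_1$-invariant, so $\xi''=\xi+O(\varepsilon)$. ∎

### 5.2. The torus action on functions

Choose a compact open $\mathcal K\subset M_\Omega$ meeting every $G$-orbit. Let $\mathcal H^0(\Omega)$ be the span of the $G$-translates of $\mathcal W(\mathcal K)$. By (3.2), two choices of $\mathcal K$ give the same space for small $\varepsilon$. By Proposition 5.1.1(2), disjoint cells give orthogonal spaces.

**Theorem 5.2.1.** *For small $\varepsilon$ there is a smooth unitary action $U$ of $T$ on $\mathcal H^0(\Omega)$, commuting with $G$, such that for bounded $t$,*
$$U_tW_\xi\varphi=W_{t\xi}\,u_\xi(t)\varphi. \tag{5.2}$$
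*For $\Phi\in\mathcal W(\mathcal K)$, the support of $U_t\Phi$ meets a given compact subset of $X$ only for $t$ in a compact set independent of $\varepsilon$.*

*Proof.* Let $t$ be bounded. We claim that, for all $g\in G$,
$$\langle gW_{t\xi}u_\xi(t)\varphi,\ W_{t\xi'}u_{\xi'}(t)\varphi'\rangle=\langle gW_\xi\varphi,\ W_{\xi'}\varphi'\rangle. \tag{5.3}$$
Suppose that either side is nonzero. Since $G_{t\xi}=G_\xi$, Proposition 5.1.1(2) gives $g=bl\exp(\varepsilon Y)$ and $b^{-1}\xi'=\xi+\varepsilon w$, with $b$, $Y$ and $w$ bounded. By (3.1)–(3.3) and Proposition 5.1.1(1), the right side is
$$\psi\Big(\frac{I(\xi,b^{-1}\xi')}{\varepsilon^2}-\frac{\langle\mu(\xi),Y\rangle}{\varepsilon}\Big)\,\big\langle l_*\rho(Y_\xi)\varphi,\ \rho(w)b_*^{-1}\varphi'\big\rangle .$$
This expression is unchanged on applying $t$. Indeed, $t$ preserves $\lambda$ and $\mu$, and $u(t)$ is a smooth unitary family of intertwiners commuting with $G$. This proves (5.3).

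So (5.2) defines $G$-equivariant isometries for $t$ in any fixed compact set, and they satisfy $U_tU_{t'}=U_{tt'}$ there. The group $T$ is the product of a compact group and a lattice, so it is compactly presented. Hence $U$ extends to $T$. As in (3.3), for $\xi\in M_a$ and bounded $s\in\mathfrak t$,
$$U_{\exp(\varepsilon s)}W_\xi\varphi=\psi(-\langle a,s\rangle/\varepsilon)\,W_\xi\,\rho(s_\xi)\varphi. \tag{5.4}$$
In particular the action is smooth.

For the last assertion, it suffices to treat packets along one section $a\mapsto\xi(a)=(x(a),a)$ as in §2.2, since finitely many such sections meet all orbits. Let $A_L$ be the split center of $L$. Let $\mathfrak k'$ be a lattice graded by the weights of $A_L$, and put $K'=\exp(\varepsilon\mathfrak k')$.

Let $\mathcal V$ be the span of the $K'$-translates of the $W_{\xi(a)}\varphi_0$. If $\mathfrak k'$ is large, $\mathcal V$ contains $W_{\xi(a)}\varphi$ for all $\varphi$ in a prescribed finite set. Fix a uniformizer $\varpi$, and choose generators for the monoid cut out in $X_*(A_L)(\varpi)$ by each closed chamber. For each generator $z$, formulas (3.2) and (5.2) give
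$$U_{p(z)}\mathcal V\subset\operatorname{span}(K'z\mathcal V).$$

For $z_1,\dots,z_m$ in one closed chamber, the Iwahori factorization gives $K'z_1K'\cdots z_mK'=K'z_1\cdots z_mK'$. So, for every $z\in X_*(A_L)(\varpi)$, the functions in $U_{p(z)}\mathcal V$ are supported in $K'zK'x(\Omega)$. By Proposition 2.1.1(3), this set meets a given compact set only if $p(z)$ is bounded. The elements $p(z)$ are cocompact in $T$, which completes the proof. ∎

### 5.3. Eigenfunctions

We now show that nothing further is contributed by the points of $X$ near infinity. Let $\Omega$ and $\mathcal Z$ be as in Theorem 1.2.1(3), and put $K=\exp(\varepsilon\mathfrak k)$.

**Proposition 5.3.1.** *There is a compact open $\mathcal K\subset\mu^{-1}(\mathcal Z)$ with the following property, for $\mathfrak k$ and then $\varepsilon$ sufficiently small. For $Z\in\mathcal Z$, every $\chi_Z$-eigenfunction of $K$ in $\mathcal F(X)$ is a linear combination of functions $U_tW_\eta\varphi_0$, with $\eta\in\mathcal K$ and $\mu(\eta)=Z+O(\varepsilon)$.*

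Here $t$ belongs to the torus of the cell of $\eta$, and may be unbounded.

*Proof.* Suppose that a $\chi_Z$-eigenfunction is nonzero at $y$. Then $\chi_Z$ agrees with the character defined by $\nu_y$ on $K\cap G_y$. Hence $\chi_Z=\chi_{Z'}$ for some $(y,Z')\in M$, and $Z'=Z+O(\varepsilon)$ uniformly in $y$. The hypothesis on $\Omega$ then forces $Z'\in\mathcal Z$.

It therefore suffices to treat, for each $\xi=(y,Z)\in\mu^{-1}(\mathcal Z)$, the $\chi_Z$-eigenfunction $f_\xi$ supported on $Ky$.

Fix an ultrametric norm on $V$. Every such $\xi$ is a translate of a bounded point by an element of the center of $G_Z$. By Proposition 2.1.1(3), $\log\|y\|$ is, up to a bounded error, a proper convex homogeneous function of the valuation of the image of that element in the torus. Moving a fixed distance toward the origin lowers such a function by a fixed amount.

So we can choose $\mathcal K$ such that every $\xi\notin\mathcal K$ admits a bounded central element $z\in G_Z$ with $\|z^{-1}y\|\le\|y\|/2$. We also arrange that $\mathcal K$ meets every $G$-orbit and every torus orbit in $\mu^{-1}(\mathcal Z)$.

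Let $\mathcal M$ be the span of the $U_tW_\eta\varphi_0$ with $\eta\in\mathcal K$. For small $\mathfrak k$, each of these is a $\chi_{\mu(\eta)}$-eigenfunction. It is thus enough to prove $f_\xi\in\mathcal M$, which we do by induction on $\|y\|$.

If $\xi\in\mathcal K$, then by (3.3) $f_\xi$ is a multiple of the packet at $\xi$ whose profile is the characteristic function of $\mathfrak k\cdot y$. So it lies in $\mathcal M$.

Otherwise, take $z$ as above. The function $z^{-1}f_\xi$ is a $\chi_Z$-eigenfunction of a normal subgroup of $K$ of bounded index. The group $K$ acts commutatively on such functions, since $\chi_Z$ is trivial on its commutators. Elements $1+O(\varepsilon)$ preserve the norm. So $z^{-1}f_\xi$ is a finite combination of functions $f_{(y',Z')}$, with $Z'=Z+O(\varepsilon)$ and $\|y'\|\le\|y\|/2$.

By induction, it is a combination of functions $U_tW_\eta\varphi_0$ with $\mu(\eta)=Z+O(\varepsilon)$. Now $zW_\eta\varphi_0$ is a packet at the bounded point $z\eta$, whose moment $Z+O(\varepsilon)$ lies in $\mathcal Z$. By (5.2) it belongs to $\mathcal M$. Hence so does $f_\xi$. ∎

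## 6. Completion of the proofs

### 6.1. The Plancherel formula

*Proof of Theorem 1.2.1.* (1) By Theorem 5.2.1, the function $t\mapsto\langle U_t\Phi,\Phi'\rangle$ is locally constant and compactly supported. It is positive definite when $\Phi=\Phi'$. Fourier inversion gives the formula, with the integral taken over all unitary characters.

Let $\xi\in M_a$, and let $\theta$ be represented by $b\in\mathfrak t^*$. By (5.4),
$$\mathcal J_\theta(W_\xi\varphi\otimes\overline{W_\xi\varphi'})=|\varepsilon|^r\int_{\mathfrak t}\psi\Big(\frac{\langle b-a,s\rangle}{\varepsilon}\Big)\langle\rho(s_\xi)\varphi,\varphi'\rangle\,ds. \tag{6.1}$$
This vanishes unless $b=a+O(\varepsilon)$. So only $\Theta(\Omega)$ contributes.

(2) Put $a=a(\theta)$, and write $[\Phi]$ for the image of $\Phi$ in the completion. By (6.1) and (3.1), the completion is generated by the packets at points of $M_a$.

For each $O$, choose $\xi\in M_a$ with $Z=\mu(\xi)\in O$. Let $\Pi_{\theta,O}$ be generated by the vectors $[W_\xi\varphi]$. The set $\mu^{-1}(O)\cap M_a$ is one $G\times T$-orbit, so these subspaces span.

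They are mutually orthogonal. Indeed, the proof of (5.1) used only the eigenfunction property, which $U_t$ preserves, and the rational orbits in a geometric orbit are open.

For $b=a$, the right side of (6.1) is the inner product on the $\mathfrak t$-coinvariants of $\mathcal S_\xi$. These form the Heisenberg representation $\mathcal S(\mathfrak g/\mathfrak l)$ of the symplectic space $\mathfrak t_\xi^\perp/\mathfrak t_\xi=\mathfrak g/\mathfrak l$.

Apply Proposition 5.3.1 to a suitable union of cells containing $\Omega$. A bounded point of $M_\Omega$ with moment $Z+O(\varepsilon)$ has the form $t(\xi+O(\varepsilon))$ with $t$ bounded. So the $\chi_Z$-eigenspace of $\Pi_{\theta,O}$ is spanned by vectors $[W_\xi\varphi]$, and equals $\mathcal S(\mathfrak g/\mathfrak l)^{\mathfrak k}$.

By (3.3) and the Stone–von Neumann theorem, this eigenspace is irreducible under the elements $\exp(\varepsilon Y)$, with $Y$ in the lattice of $\mathfrak g/\mathfrak l$ dual to $\mathfrak k$. It also generates $\Pi_{\theta,O}$. So every $G$-endomorphism of $\Pi_{\theta,O}$ is a scalar.

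(3) Orthogonality was shown in §5.2. The rest is Proposition 5.3.1, since compactly supported eigenfunctions are dense among the square-integrable ones.

(4) By finite Fourier expansion, $\delta_\varepsilon$ is a sum of orthogonal packets $W_{(x,p)}\varphi_0$ with equal coefficients, where $p$ runs over $\Lambda$ modulo a lattice of size $\varepsilon$. The proportion of them centered in $M_\Omega$ is $\operatorname{vol}(\Lambda\cap M_\Omega)/\operatorname{vol}(\Lambda)$. ∎

**Remark 6.1.1.** For bounded $l\in L$, formulas (3.2) and (5.2) give
$$l\,[W_\xi\varphi]=\theta(p(l))\,\big[W_\xi\,u_\xi(p(l))^{-1}l_*\varphi\big].$$
The operators on the right induce a Weil representation of $L$ on $\mathcal S(\mathfrak g/\mathfrak l)$. Thus $\Pi_{\theta,O}$ is attached, in the manner of [Ho], to the character $\theta\circ p$ of the twisted Levi subgroup $L$.

### 6.2. Stability and transfer

*Proof of Theorem 1.2.2.* Work in either case (A) or (W), and let $n=\dim X$. Define a map to functions on $T$ by
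$$\mathcal A(\Phi\otimes\overline{\Phi'})(t)=\langle U_t\Phi,\Phi'\rangle .$$
Then $\mathcal J_\theta$ is $\mathcal A$ followed by the Fourier transform at $\theta$. Regard $\mathcal C$ as a subset of $T^*T$. We will construct an isomorphism $\mathcal Q:\mathcal W(\beta\mathcal C)\to\mathcal W(\mathcal C)$ such that
$$\mathcal A=\mathcal Q\circ\pi_*\quad\text{on }\mathcal W(\mathcal N). \tag{6.2}$$

Both $\mathcal A$ and $\pi_*$ are $G$-invariant. By (3.3), they kill a packet at $(\xi,\xi')$ unless $\mu(\xi)=\mu(\xi')+O(\varepsilon)$. In that case $(\xi,\xi')$ is within $O(\varepsilon)$ of $\Gamma$, by (2.1). Using (3.1), it suffices to consider
$$\Psi=W_\xi\varphi\otimes\overline{W_{t\xi}\varphi'},\qquad \xi\in M_a,\quad j=(a,t)\in\mathcal C .$$

By (3.5),
$$\pi_*\Psi=|\varepsilon|^{n-r/2}\,W_{\tilde\beta(j)}\,R(\varphi\otimes\bar\varphi').$$
Here $R$ takes coinvariants under the tangent space to the $G$-orbit of $(\xi,-t\xi)$. Since $R$ is surjective, $\pi_*$ maps $\mathcal W(\mathcal N)$ onto $\mathcal W(\beta\mathcal C)$.

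By Theorem 5.2.1, the function $\mathcal A\Psi$ is supported within $O(\varepsilon)$ of $t$. By (5.4),
$$\mathcal A\Psi=|\varepsilon|^{r/2}\,W_j\varphi_1,\qquad\varphi_1(s)=\langle u_\xi(t)\rho(s_\xi)\varphi,\varphi'\rangle .$$

The tangent space of $\Gamma$ is spanned by the torus directions and the graph of $dt$. The torus directions act on $\varphi_1$ by translations. A vector $(w,dt(w))$ multiplies it by the character attached to $d\mu_{\rm inv}(w)$. In particular, the directions of the $G$-orbit act trivially. Hence
$$\varphi_1=v_j\,R(\varphi\otimes\bar\varphi')$$
for a unique intertwiner $v_j$ over $d\beta^{-1}$.

We must check that $v_j$ does not depend on $\xi\in M_a(F)$. It is determined by the functional $\varphi_1(0)=\langle u_\xi(t)\varphi,\varphi'\rangle$. By Proposition 4.1.1, this is the integral (3.4) times a scalar depending only on $j$.

Integrate first along the $G$-orbit. The integral becomes that of $(\rho(w)R(\varphi\otimes\bar\varphi'))(0)$, where $w$ runs over the image under $d\beta$ of the $\mathfrak t^*$-direction, modulo vertical vectors. This space depends only on $j$. The square of its measure is the absolute value of a tensor built from $G$-invariant algebraic data. Any two choices of $\xi$ are conjugate under $G(\bar F)$, so the measure also depends only on $j$.

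Taking a local section $a\mapsto\xi(a)$ shows that $v_j$ is smooth in $j$. Since $\tilde\beta$ preserves Liouville forms, Lemma 3.2.1 gives an isomorphism
$$\mathcal Q\,W_{\tilde\beta(j)}\varphi=|\varepsilon|^{r-n}\,W_j\,v_j\varphi ,$$
and it satisfies (6.2). This proves (1).

Let $\mathcal Q^K$ and $v_j^K$ denote the same objects in case (W). The Fourier transform on $T$ is injective. So the identities $\mathcal J_\theta\circ\mathcal T=\mathcal J_\theta^K$ hold for all $\theta$ if and only if
$$\mathcal T=\mathcal Q^{-1}\circ\mathcal Q^K .$$
Finally, $W_{\tilde\beta^K(j)}=\psi(S(j)/\varepsilon^2)\,W_{\beta^K(j)}$ by §2.3. This gives the stated formula, with $B_j=v_j^{-1}v_j^K$. ∎
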